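\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\deldel}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\renewcommand{\Re}{\operatorname{Re}}
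\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Weighted cscK metrics on klt pairs]
{Weighted cscK metrics and multiplier Hermitian-Einstein metrics on klt pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a K\"ahler class on a compact klt pair contains a weighted
cscK metric if and only if the weighted Mabuchi functional is coercive,
and that this metric is unique up to automorphisms. No condition is
imposed on a resolution of singularities, and the positive weight is
arbitrary. The proof shows that every finite energy minimizer is regular.
As an application, a log Fano pair admits a multiplier Hermitian-Einstein
metric of type $\sigma$ if and only if it admits a $\sigma$-extremal
K\"ahler metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a compact K\"ahler manifold, a constant scalar curvature K\"ahler
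(cscK) metric exists exactly when the Mabuchi functional is coercive
\cite{DR17,BDL20,CC1,CC2}. He \cite{He19} extended this to extremal
metrics. Nakagawa-Nakamura \cite{NN} extended it to $\sigma$-extremal
metrics, a class suggested by Mabuchi's multiplier Hermitian-Einstein
metrics \cite{Ma03}. All of these are weighted cscK metrics in the sense
of Lahdili \cite{Lah19}. In this paper we prove both directions of the
equivalence on singular spaces with a boundary divisor, for all weights.

Let $X$ be a connected normal compact complex space of dimension $n$ with
a K\"ahler form $\omega$, and let $D$ be an effective $\mathbb{Q}$-divisor
such that $(X,D)$ is klt. Put $X^\circ:=X_{\rm reg}\setminus\Supp D$. Fix
a compact torus $T\subset\Aut_0(X,D)$, possibly trivial, which preserves
$\omega$. Let $V_1,\dots,V_r$ be holomorphic vector fields whose imaginary
parts form a basis of its Lie algebra. An {\it equivariant form} is a
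closed $T$-invariant real $(1,1)$-form $\chi$ together with a smooth
$T$-invariant $\mathbb{R}^r$-valued map $\theta_\chi$ such that
$i_{V_a}\chi=\ii\,\dbar\theta_{\chi,a}$. We assume that $\omega$ is
equivariant, with map $\theta$. For an invariant function $f$ we attach
the map $Vf:=(V_af)_a$ to $\deldel f$. For an invariant volume form $\nu$
we attach $-L_V\nu/\nu$ to $\Ric(\nu):=-\deldel\log\nu$.

Fix smooth functions $v>0$ and $w$ on $\mathbb{R}^r$. We write
$\lambda:=\log v$, denote its derivatives by $\lambda_a,\lambda_{ab}$, and
sum over repeated indices. For an invariant potential $\phi$ put
\begin{gather*}
\omega_\phi:=\omega+\deldel\phi,\qquad
\theta_\phi:=\theta+V\phi,\qquad
\nu_\phi:=v(\theta_\phi)\,\omega_\phi^n,\\
\Lambda_\phi\chi:=\tr_{\omega_\phi}\chi+\lambda_a(\theta_\phi)\theta_{\chi,a},
\qquad \square_\phi f:=\Lambda_\phi(\deldel f).
\end{gather*}
Let $\mu$ be the adapted measure of a smooth $T$-invariant Hermitian
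metric on $K_X+D$ (see \cite{EGZ09,BBEGZ}). Its Ricci form on $X^\circ$
extends to a smooth form $\eta_\mu$ on $X$.

\begin{definition}\label{def}
Let $\cH$ be the set of bounded $T$-invariant $\omega$-psh functions
$\phi$ such that $\omega_\phi$ is a smooth K\"ahler metric on $X^\circ$
and $F_\phi:=\log(\nu_\phi/\mu)$ is bounded. For $\phi\in\cH$, we call
$\omega_\phi$ a {\it $(v,w)$-cscK metric} if
$\Lambda_\phi\Ric(\nu_\phi)=w(\theta_\phi)$ on $X^\circ$, that is,
$$
\square_\phi F_\phi=\Lambda_\phi\eta_\mu-w(\theta_\phi).
$$
\end{definition}

The equation forces $\int(\Lambda_0\eta_\mu-w(\theta))\nu_0=0$ (see
Lemma~\ref{ibp}), and we assume this throughout. When $v=1$ the equation
reads $S(\omega_\phi)=w(\theta_\phi)$, where $S$ is the scalar curvature.
It then includes the $h$-modified and $\sigma$-extremal metrics of
\cite{NN}.

Let $K$ be the weighted Mabuchi functional on the space $\cE^1$ of
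$T$-invariant potentials of finite energy. Let $G$ be the identity
component of the centralizer of $T$ in $\Aut_0(X,D)$. We say that $T$ is
{\it maximal} if it is a maximal compact torus in the reduced automorphism
group (see Section~\ref{sec:coer}). Our first result is the following.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(i)] There exists a $(v,w)$-cscK metric in the class of $\omega$.
\item[(ii)] The functional $K$ has a minimizer in $\cE^1$.
\item[(iii)] The functional $K$ is $G$-coercive
(see Definition~\ref{coercive}).
\end{enumerate}
The minimizers of $K$ are exactly the potentials of $(v,w)$-cscK metrics,
and any two such metrics differ by an element of $G$. If $T$ is maximal,
then $G$ can be replaced by $T^{\mathbb{C}}$ in these statements.
\end{theorem}

For smooth $X$, $D=0$ and $v=1$ this contains the main theorem of
\cite{NN}. For smooth $X$, $D=0$ and general weights,
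(i)$\Rightarrow$(iii) is due to Apostolov-Jubert-Lahdili \cite{AJL}. The
converse was proved for log-concave $v$ by Di Nezza-Jubert-Lahdili
\cite{DJL} and Han-Liu \cite{HL}, and for all $v$ by Jubert-Pan \cite{JP}.
Zheng \cite{Zh} treated cscK metrics with cone singularities along a
smooth divisor.

For singular $X$, earlier work concerns (iii)$\Rightarrow$(i) with $D=0$.
Pan-T\^o-Trusiani \cite{PTT} proved it for cscK metrics on smoothable
varieties. Pan-T\^o \cite{PT}, building on Boucksom-Jonsson-Trusiani
\cite{BJT}, proved it for log-concave $v$ when $X$ has a resolution of
Fano type. Very recently Liu \cite{Liu} obtained cscK metrics from
coercivity on klt varieties without the assumption on the resolution, so
that case of Theorem~\ref{main} is not new. To our knowledge, the
implication (i)$\Rightarrow$(iii), the regularity of all minimizers and
the uniqueness are new on general klt spaces, even for cscK metrics. So is
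the existence for arbitrary $v$ and $D$. On projective klt varieties,
coercivity is identified with weighted uniform K-stability in
\cite[Appendix~A]{FHX}. Theorem~\ref{main} supplies the analytic part of
that Yau-Tian-Donaldson correspondence in both directions.

The boundedness of $F_\phi$ in Definition~\ref{def} prescribes the cone
angles along $D$, so it cannot be omitted when $D\ne0$. It is not part of
the definition in \cite{PTT,PT}. The metrics constructed there minimize
$K$, and hence satisfy it by Theorem~\ref{main}. We do not decide whether,
for $D=0$, it holds for every solution on $X^\circ$ with bounded
potential.

The proof uses an approximate equation on a resolution, whose functional
is in general not convex. We solve it by Leray-Schauder degree under an
entropy constraint. The constraint is shown to be inactive only after
passing to the limit, where convexity is available. The converse rests on
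a truncation of the entropy near the singular set.

Next suppose that $(X,D)$ is a log Fano pair, and choose $\mu$ so that
$\omega=\eta_\mu$ as equivariant forms. Let $\sigma$ be a smooth function
on $\mathbb{R}^r$ with $\int e^{-\sigma(\theta)}\omega^n=\int\omega^n$.
For $\phi\in\cH$, we call $\omega_\phi$ a {\it $\sigma$-soliton} if
$e^{-\sigma(\theta_\phi)}\omega_\phi^n$ is a constant multiple of
$e^{-\phi}\mu$. This is the multiplier Hermitian-Einstein equation. We
call $\omega_\phi$ {\it $\sigma$-extremal} if
$S(\omega_\phi)-n=1-e^{-\sigma(\theta_\phi)}$. Our second result is an
application of the first.

\begin{theorem}\label{second}
A log Fano pair admits a $\sigma$-soliton if and only if it admits a
$\sigma$-extremal K\"ahler metric in the class $-2\pi c_1(K_X+D)$.
\end{theorem}

For Fano manifolds, the ``only if'' part is due to Nakagawa-Nakamura
\cite{NN} and the ``if'' part to Apostolov-Lahdili-Nitta \cite{ALN}. See
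also \cite{Nak}. Our proof is a direct comparison of the two energy
functionals.

\subsection*{Organization}
Section~\ref{sec:pre} introduces the resolution and the energy
functionals. In Section~\ref{sec:main} we deduce Theorem~\ref{main} from
convexity, regularity and uniqueness theorems, and then prove these in
turn. Section~\ref{sec:fano} contains the proof of Theorem~\ref{second}.

\section{Preliminaries}\label{sec:pre}

\subsection{A resolution}
Let $\pi:Y\to X$ be the functorial log resolution of $(X,D)$. It is
$\Aut_0(X,D)$-equivariant, and it is an isomorphism wherever $X$ and
$\Supp D$ are smooth. We omit $\pi^*$ from the notation. Write
$Z:=Y\setminus X^\circ=\bigcup E_i$, and let $\Exc\subset Z$ be the
exceptional divisor. Let $s_i$ define $E_i$, with $|s_i|\leq1$ for an
invariant Hermitian metric of curvature $c_i$. Then
$\mu=\prod|s_i|^{2a_i}dV$ for a smooth volume form $dV$. Here $a_i>-1$,
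and $a_i\geq0$ only if $E_i\subset\Exc$.

There are an equivariant K\"ahler form $\omega_Y$ and a function
$\rho_E=\sum_{E_i\subset\Exc}b_i\log|s_i|^2$, with $b_i>0$, such that
$\omega_{\rho_E}=2\omega_Y$ off $\Exc$. For small $b>0$ put
$$
\rho:=\rho_E+b\sum\nolimits_i\log|s_i|^2-1,\qquad \ell:=-\log(-\rho).
$$
On $X^\circ$ we have $\omega_\rho\geq\omega_Y$ and
$\omega_\ell\geq\ii\partial\ell\wedge\dbar\ell$, and $V\rho$, $V\ell$ are
bounded. Fix a smooth increasing $\xi$ which is $0$ on $(-\infty,-2]$ and
$1$ on $[-1,\infty)$. The functions $\zeta_\delta:=\xi(\delta\ell)$ have
compact support in $X^\circ$, tend to $1$ as $\delta\to0$, and satisfy
\begin{equation}\label{cutoff}
\pm\deldel\zeta_\delta\leq C\delta(\omega+\omega_\ell),\qquad
\ii\partial\zeta_\delta\wedge\dbar\zeta_\delta\leq C\delta^2\omega_\ell.
\end{equation}

For $0<\e\leq1$ set
$$
\omega_\e:=\omega+\e\omega_Y,\qquad
\mu_\e:=\prod(|s_i|^2+\e)^{a_i}dV.
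$$
Let $\cH_\e$ be the space of smooth invariant K\"ahler potentials for
$\omega_\e$. For $\phi\in\cH_\e$, the symbols
$\omega_\phi,\theta_\phi,\nu_\phi,F_\phi$ refer to $(\omega_\e,\mu_\e)$.
We use three facts, uniformly in $\e$.

\begin{enumerate}
\item[(A)] The maps $\theta_\phi$ are uniformly bounded for $\phi$ in
$\cH$ or $\cH_\e$. Indeed, $\theta_{\phi,a}$ is nondecreasing along the
flow of $\Re V_a$, and it differs from $\theta_{\omega_\e,a}$ by the
derivative of a bounded function along this flow. So it lies between the
extreme values of $\theta_{\omega_\e,a}$.
\item[(B)] (Chern-Levine-Nirenberg.) Consider wedge products of top degree
of $\omega_Y$ and of currents $\omega_\e+\deldel\phi\geq0$ with
$|\phi|\leq C$. The integral of $-\rho$ against them is uniformly bounded,
so they have uniformly small mass near $Z$. Their mass remains finite if
one factor is replaced by $\omega_\ell$. The same holds on compact subsets
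of the product of $Y$ with a Riemann surface.
\item[(C)] The densities $\mu_\e/dV$ are bounded in $L^p$ for some $p>1$.
Hence there is $\alpha>0$ with $\int e^{-\alpha\psi}\mu_\e\leq C$ for all
$\omega_\e$-psh $\psi$ with $\sup\psi=0$. If $\psi\in\cH_\e$ and
$\omega_\psi^n/dV$ is bounded in $L^p$ for some $p>1$, then the
oscillation of $\psi$ is bounded \cite{EGZ08,DP}.
\end{enumerate}

On invariant functions,
$\square_\phi f=\Delta_\phi f+\langle\partial f,\partial\lambda(\theta_\phi)\rangle$
is the Laplacian of the metric $\omega_\phi$ with the measure $\nu_\phi$.

\begin{lemma}\label{ibp}
Let $\phi\in\cH$, and let $f$ be a bounded smooth invariant function on
$X^\circ$ with $\square_\phi f\in L^1(\nu_\phi)$. Then
$\int\square_\phi f\,\nu_\phi=0$ and
$\int|\partial f|^2\nu_\phi=-\int f\,\square_\phi f\,\nu_\phi$. In
particular, $f$ is constant if $\square_\phi f=0$.
\end{lemma}

\begin{proof}
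By \eqref{cutoff} and (B), $\square_\phi\zeta_\delta\to0$ in
$L^1(\nu_\phi)$. Integrate $\square_\phi f$ and $\square_\phi(f^2)$
against $\zeta_\delta\nu_\phi$ and let $\delta\to0$.
\end{proof}

\subsection{The metric completion}
Let $E$ be the Monge-Amp\`ere energy. Put $\cE^1_0:=\cE^1\cap E^{-1}(0)$
and $I(\phi,\psi):=\int(\phi-\psi)(\omega_\psi^n-\omega_\phi^n)$. We
recall the following from \cite{BBEGZ,DDL} and \cite[Section~1]{BJT}.

\begin{enumerate}
\item[(D)] The Darvas metric $d_1$ is complete on $\cE^1$. Two points are
joined by a psh geodesic, which has constant speed and depends
continuously on its endpoints. The energy $E$ is affine along it. If the
endpoints are bounded, the geodesic is uniformly Lipschitz in $t$ and
solves the homogeneous Monge-Amp\`ere equation.
\item[(E)] The functional $I$ satisfies the triangle inequality up to a
constant factor. On $\cE^1_0$, the quantities $1+I(\phi,0)$ and
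$1+d_1(\phi,0)$ are comparable, and $I(\phi_j,\phi)\to0$ if and only if
$d_1(\phi_j,\phi)\to0$.
\item[(F)] For potentials in a fixed $d_1$-ball,
$\int|\phi-\psi|\,\omega_{\phi_1}\wedge\dots\wedge\omega_{\phi_n}
\leq Cd_1(\phi,\psi)^{2^{-n}}$.
\item[(G)] The potentials $\phi\in\cE^1_0$ for which the entropy of
$\omega_\phi^n$ relative to $\mu$ is at most $C$ form a compact set.
\end{enumerate}

Let $\cS$ be the set of invariant $\omega$-psh functions which are smooth
on $Y$. Suppose that $\phi$ is bounded, invariant, smooth on $X^\circ$ and
$\omega_\e$-psh, where $0\leq\e\leq\delta<1$. With a regularized maximum
and a constant $k\geq\sup|\phi|+2$, put
$$
\phi^{[\delta]}:=\widetilde{\max}\{(1-\delta)\phi+\delta\rho,\,-k\}.
$$
Since $\omega_\rho\geq\omega_Y$, this function belongs to $\cS$, and it is
constant near $Z$. Functions of this kind are dense in $\cE^1$. Indeed, a
bounded $\phi\in\cE^1$ is a decreasing limit of functions
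$\phi_j\in\cH_{1/j}$ by Demailly's regularization and averaging over $T$.
The functions $\phi_j^{[1/j]}$ are uniformly bounded and converge to
$\phi$ in capacity, hence in $d_1$.

\subsection{Energy functionals}
A {\it datum} is a pair $\fa=(\eta,w)$, where $\eta$ is an equivariant
form on $Y$ with $\pm\eta\leq A\omega$ for some $A>0$, and $w$ is a smooth
function on $\mathbb{R}^r$. Put $R_\phi:=\Lambda_\phi\eta-w(\theta_\phi)$.
By \cite[Lemmas~2--4]{Lah19}, on $\cH_\e$ the mass of $\nu_\phi$ and the
$\nu_\phi$-average $\underline R$ of $R_\phi$ do not depend on $\phi$, and
there is a functional $\J_{\fa,\e}$ vanishing at $0$ with
$$
\delta\J_{\fa,\e}=-\int\delta\phi\,(R_\phi-\underline R)\,\nu_\phi .
$$
The form $R_\phi\nu_\phi$ involves no division by $\omega_\phi^n$. So we
may let $\e\to0$ and obtain a functional $\J_\fa$ on $\cS$. By (F), it
extends continuously to $\cE^1$ and is bounded on bounded sets. For
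$\phi\in\cH$, the mass and the average have the same values as on $\cS$,
by (B) applied to $\phi^{[\delta]}$.

For $\phi\in\cE^1$ the map $\theta_\phi$ is defined almost everywhere and
is bounded. If $\omega_\phi^n$ is absolutely continuous, we put
$H(\phi):=\int F_\phi\,\nu_\phi$, and otherwise $H(\phi):=+\infty$. By
(G), the sublevel sets of $H$ in $\cE^1_0$ are relatively compact. Define
$$
K_\fa:=H+\J_\fa .
$$
We write $H_\e$ and $K_{\fa,\e}$ for the same functionals on $\cH_\e$.
Their Euler-Lagrange equation is
\begin{equation}\label{eq}
\square_\phi F_\phi=R_\phi-\underline R .
\end{equation}
The {\it weighted Mabuchi functional} is $K:=K_{\fa_0}$, where
$\fa_0:=(\eta_\mu,w)$.

For $\psi\in\cS$ constant near $Z$, consider the datum
$\fb_\psi:=(-\omega_\psi,\,-n-x_a\lambda_a(x))$. For $\e=0$ it has
$R_\phi=\square_\phi(\phi-\psi)$. Put
$\J_\psi:=\J_{\fb_\psi}-\J_{\fb_\psi}(\psi)$. Along the segment
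$\phi_s=\psi+s(\phi-\psi)$ we have
$\J_\psi(\phi)=\int_0^1s\int|\partial(\phi-\psi)|^2_{\omega_{\phi_s}}\nu_{\phi_s}\,ds$.
Therefore
\begin{equation}\label{JI}
C^{-1}I(\phi,\psi)\leq\J_\psi(\phi)\leq CI(\phi,\psi),
\end{equation}
with $C$ independent of $\psi$.

\begin{lemma}\label{limit}
The functional $H$ is lower semicontinuous on $\cE^1$. If
$\phi_\e\in\cH_\e$ are uniformly bounded and converge locally uniformly on
$X^\circ$ to $\phi$, then $\J_{\fa,\e}(\phi_\e)\to\J_\fa(\phi)$ and
$H(\phi)\leq\liminf H_\e(\phi_\e)$.
\end{lemma}

\begin{proof}
In both situations the Monge-Amp\`ere measures converge weakly. If the
entropies are bounded, their densities are uniformly integrable, and so
converge weakly in $L^1$. The potentials converge in $W^{1,1}$, so the
bounded factors $v(\theta_{\phi_\e})$ converge in measure. Thus the
weighted measures converge weakly, and the assertions on $H$ follow from
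the lower semicontinuity of relative entropy.

Put $\psi_\e:=\phi_\e^{[\e]}\in\cS$. By (B), we have $\psi_\e\to\phi$ in
$d_1$ and $\J_{\fa,\e}(\phi_\e)-\J_{\fa,\e}(\psi_\e)\to0$. Integration
along the segment from $0$ to $\psi_\e$ gives
$\J_{\fa,\e}(\psi_\e)-\J_\fa(\psi_\e)=O(\e)$.
\end{proof}

\begin{lemma}\label{dense}
If $H(\phi)<\infty$, then there are $\phi_j\in\cH$ such that
$\phi_j\to\phi$ in $d_1$, $H(\phi_j)\to H(\phi)$, and
$\nu_{\phi_j}\to\nu_\phi$ in total variation.
\end{lemma}

\begin{proof}
Write $\omega_\phi^n=f\mu$. Choose smooth positive invariant functions
$f_j$ on $Y$, with the same integral as $f$, such that $f_j\to f$ and
$f_j\log f_j\to f\log f$ in $L^1(\mu)$. By \cite{EGZ09} and
\cite[Theorem~B.1]{BBEGZ}, the equation $\omega_{\phi_j}^n=f_j\mu$ has a
solution in $\cH$ with $E(\phi_j)=E(\phi)$. By (G) and uniqueness for the
Monge-Amp\`ere equation, $\phi_j\to\phi$ in $d_1$. Then
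$\theta_{\phi_j}\to\theta_\phi$ in measure, and Vitali's theorem applies.
\end{proof}

\subsection{The notion of the coercivity}\label{sec:coer}
For $g\in G$ write $g^*\omega=\omega+\deldel u_g$ with $E(u_g)=0$, and put
$g[\phi]:=u_g+g^*\phi$. This action preserves $d_1$, $E$ and $I$
\cite[Section~1]{BJT}. We also have
$\theta_{g[\phi]}=g^*\theta_\phi$, since the two sides differ by a
constant which vanishes by (A).

The {\it reduced automorphism group} is the identity component of the
subgroup of $\Aut_0(X,D)$ acting trivially on the Albanese torus of $Y$.
It is a linear algebraic group acting meromorphically on $Y$. In
particular, its algebraic subgroups have locally closed orbits and
algebraic stabilizers \cite{Fuj}.

\begin{definition}\label{coercive}
Put $d_{1,G}(\phi,\psi):=\inf_{g\in G}d_1(\phi,g[\psi])$. We say that $K$
is {\it $G$-coercive} if there is $C>0$ such that
$K(\phi)\geq C^{-1}d_{1,G}(0,\phi)-C$ for all $\phi\in\cE^1_0$.
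\end{definition}

\begin{lemma}\label{inv}
If $K$ is bounded from below, then it is $G$-invariant.
\end{lemma}

\begin{proof}
Write $g^*\mu=e^f\mu$, so that $f$ is smooth and
$g^*\eta_\mu=\eta_\mu-\deldel f$. If $H(\phi)<\infty$, then
$$
K(g[\phi])-K(\phi)=\int f\,\nu_{g[\phi]}+\J_{\fa_0}(g[\phi])-\J_{\fa_0}(\phi).
$$
The first variation of $\int f\nu_\psi$ is
$\int\delta\psi\,\square_\psi f\,\nu_\psi$, so the right side is constant
on $\cS$. It has the same value on $\cH$, by approximation with
$\phi^{[\delta]}$, and then for all $\phi$ of finite entropy, by
Lemma~\ref{dense}. This value is a character $G\to\mathbb{R}$. It is
bounded from below, hence zero.
\end{proof}

\section{A weighted cscK metric and the properness of $K$}\label{sec:main}

We first deduce Theorem~\ref{main} from Theorems~\ref{convex},
\ref{regular} and \ref{unique} below. The deduction follows the principle
of Darvas-Rubinstein \cite{DR17}.

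\begin{proof}[Proof of Theorem~\ref{main}]
By Theorems~\ref{convex} and \ref{regular}, the minimizers of $K$ are
exactly the potentials of $(v,w)$-cscK metrics. Theorem~\ref{unique} gives
the uniqueness. Under either (ii) or (iii), $K$ is $G$-invariant by
Lemma~\ref{inv}.

Assume (iii). After applying elements of $G$, a minimizing sequence in
$\cE^1_0$ is $d_1$-bounded. Its entropy is then bounded, so a subsequence
converges by (G). The limit is a minimizer by Lemma~\ref{limit}.

Assume (ii), and let $\phi_0\in\cE^1_0$ be a minimizer. If (iii) fails,
there are $\phi_j\in\cE^1_0$ with $d_{1,G}(\phi_0,\phi_j)\geq1$ and
$$
\frac{K(\phi_j)-K(\phi_0)}{d_{1,G}(\phi_0,\phi_j)}\to0.
$$
We may assume $d_1(\phi_0,\phi_j)\leq d_{1,G}(\phi_0,\phi_j)+\frac12$. Let
$\psi_j$ be the point at distance $1$ from $\phi_0$ on the geodesic to
$\phi_j$. Then $d_{1,G}(\phi_0,\psi_j)\geq\frac12$, and
$K(\psi_j)\to K(\phi_0)$ by convexity. A subsequence converges to a
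minimizer outside the $G$-orbit of $\phi_0$. This contradicts
Theorem~\ref{unique}. If $T$ is maximal, the same arguments apply to
$T^{\mathbb{C}}$.
\end{proof}

\subsection{Convexity and the minimizing property}

\begin{theorem}\label{convex}
Let $\fa=(\eta,w)$ be a datum with $\eta\leq\eta_\mu$. Then $K_\fa$ is
convex along psh geodesics in $\cE^1$, and every solution $\phi\in\cH$ of
\eqref{eq} minimizes $K_\fa$.
\end{theorem}

The truncation of the entropy used below goes back to Berman-Berndtsson
\cite{BB17}, and its combination with approximate geodesics to
Chen-Li-P\u aun \cite{CLP}. See \cite{Lah23} for smooth weighted metrics.
We insert the function $\ell$ in the truncation. This makes it possible to
compute the slope at a singular solution.

\begin{lemma}\label{approx}
For $\phi\in\cH$ there are $\phi_\e\in\cH_\e$ such that $\phi_\e$ and
$F_{\phi_\e}$ are uniformly bounded and $\phi_\e\to\phi$ in
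$C^\infty_{\rm loc}(X^\circ)$.
\end{lemma}

\begin{proof}
The functions $f_\e:=\log((\omega_\e+\deldel\phi)^n/\mu_\e)-\phi$ converge
locally uniformly on $X^\circ$ to a bounded function $f_0$. Let
$\delta(\e)\to0$ so slowly that $\zeta_{\delta(\e)}f_\e$ is uniformly
bounded. By the Aubin-Yau theorem we can solve
$$
\omega_{\phi_\e}^n=\exp(\phi_\e+\zeta_{\delta(\e)}f_\e)\,\mu_\e .
$$
Let $u_\e\in\cH_\e$ satisfy $\omega_{u_\e}^n={\rm const}\cdot\mu_\e$ and
$\sup u_\e=0$. It is bounded by (C). The maximum principle bounds
$\phi_\e-u_\e$, so $\phi_\e$ and $F_{\phi_\e}$ are bounded.

Fix $\delta\in(0,\frac12)$. The function
$\phi_\e-(1-\delta)\phi-\delta\rho$ attains its minimum in a compact
subset of $X^\circ$ independent of $\e$. At the minimum,
$\omega_{\phi_\e}\geq(1-\delta)(\omega_\e+\deldel\phi)$, and hence
$e^{\phi_\e-\phi}\geq(1-\delta)^n$ for small $\e$. Therefore
$\phi_\e\geq(1-\delta)\phi+\delta\rho-C\delta$ everywhere. Any
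$L^1$-limit $\psi$ of $\phi_\e$ thus satisfies $\psi\geq\phi$. It also
satisfies $\int e^{\psi+f_0}\mu=\int\omega^n=\int e^{\phi+f_0}\mu$, so
$\psi=\phi$. With Hartogs' lemma, this gives locally uniform convergence.

On a fixed ball in $X^\circ$ and for small $\e$, the function
$u=\phi_\e-\phi$ solves
$$
(\omega_\e+\deldel\phi+\deldel u)^n=e^u(\omega_\e+\deldel\phi)^n.
$$
This equation is smooth and uniformly elliptic near its solution $u=0$,
uniformly in $\e$. By Savin's theorem \cite{Sav}, a solution of such an
equation which is sufficiently small in $C^0$ is small in $C^{2,\alpha}$
on a smaller ball. Schauder estimates finish the proof.
\end{proof}

We record some identities for a smooth path $\phi_t\in\cH_\e$. Regard it
as a function $\Phi$ on $Y\times\Sigma$, where
$\Sigma=\mathbb{C}/\ii\,\mathbb{Z}$ has coordinate $z$ and $t=z+\bar z$.
Put
\begin{gather*}
\Omega:=\omega_\e+\deldel\Phi,\qquad \omega_t:=\omega_{\phi_t},\qquad
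c:=\ddot\phi_t-|\partial\dot\phi_t|^2,\\
U_t:=\operatorname{grad}^{1,0}\dot\phi_t,\qquad W:=\partial_z-U_t.
\end{gather*}
For a $(1,1)$-form $\alpha$ on the product, define $[\alpha]$ by
$\alpha\wedge\Omega^n=[\alpha]\,\omega_t^n\wedge\ii\,dz\wedge d\bar z$.
Then $[\alpha]=\alpha(W,\overline W)+c\tr_{\omega_t}\alpha$, where
$\alpha$ is viewed as a Hermitian form. In particular $[\Omega]=(n+1)c$.
For invariant $f$ we have
\begin{gather}
\frac{d^2}{dt^2}\int f\,\omega_t^n=\int[\deldel f]\,\omega_t^n,
\label{id1}\\
[\deldel\log\omega_t^n]=|\dbar U_t|^2+\Delta c-c\,S(\omega_t),
\label{id2}\\
[\ii\partial f\wedge\dbar\theta_{\phi,a}]=c\,V_af,\qquad
[\deldel\theta_{\phi,a}]\,\omega_t^n=L_{V_a}(c\,\omega_t^n),
\label{id3}\\
\frac{d^2}{dt^2}\J_{\fa,\e}(\phi_t)
=-\int\bigl([\eta]+c\,(R_{\phi_t}-\tr_{\omega_t}\eta-\underline R)\bigr)\nu_{\phi_t}.
\label{id4}
\end{gather}
The first is fiber integration. The second is the usual curvature formula
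for the relative canonical bundle. The third follows from
$i_{V_a}\Omega=\ii\,\dbar\theta_{\phi,a}$, and the fourth by one
integration by parts (cf.\ \cite{Lah23}). In \eqref{id4} the function
$R_{\phi_t}-\tr_{\omega_t}\eta$ is bounded, by (A).

\begin{proof}[Proof of Theorem~\ref{convex}]
Take $\phi_0,\phi_1\in\cH$ and their approximations $\phi_{i,\e}$ from
Lemma~\ref{approx}. By Chen \cite{Ch00}, for each $s>0$ they are joined by
a smooth path $\phi_t\in\cH_\e$ with $c\,\omega_t^n=s\mu_\e$. For fixed
$\e$, the forms $\Omega$ are bounded as $s\to0$, and $\Phi$ converges
uniformly to the weak geodesic $\Phi^\e$. We write $O(s)$ for a quantity
bounded by $s$ times a constant which may depend on $\e$.

For $s$ small depending on $\e$, the functions $\phi_{0,\e}-C_0t+t^2$ and
$\phi_{1,\e}-C_0(1-t)+(1-t)^2$ are subsolutions, with $C_0$ independent of
$\e$. Together with convexity in $t$, this bounds $|\Phi|$ and
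$|\dot\phi_t|$ independently of $\e$ and $s$.

\smallskip
\noindent{\it Step 1: the curvature error.}
Put $\Theta_i:=c_i+\deldel\log(|s_i|^2+\e)$ and
$e_\e:=\sum_i\e/(|s_i|^2+\e)$. Then $\Theta_i\geq-Ce_\e\omega_Y$ and
$\Ric(\mu_\e)=\eta_\mu-\sum a_i\Theta_i$. Hence, for a suitable constant
$C$,
$$
\Ric(\mu_\e)\geq\eta_\mu-\beta_\e,\qquad
\beta_\e:=\sum_{a_i>0}a_i\Theta_i+Ce_\e\omega_Y\geq0 .
$$
We claim that, uniformly for small $s$,
\begin{equation}\label{error}
\int_0^1\!\!\int[\omega]\,\omega_t^n\,dt\leq C,\qquad
\lim_{\e\to0}\int_0^1\!\!\int[\beta_\e]\,\omega_t^n\,dt=0 .
\end{equation}
Extend $\Phi$ by $\phi_{0,\e}-C_0t$ for $t\leq0$ and by
$\phi_{1,\e}-C_0(1-t)$ for $t\geq1$. The extension is $\omega_\e$-psh and
bounded for $-1<t<2$, so (B) applies to it. This gives the first
inequality. Since $\sup_{X^\circ}(e_\e/|\rho|)\to0$, it also shows that
the contribution of $e_\e\omega_Y$ tends to $0$.

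As $\Theta_i$ is closed,
$$
\int_0^1\!\!\int[\Theta_i]\,\omega_t^n\,dt
=n\int\dot\phi_t\,\Theta_i\wedge\omega_t^{n-1}\Big|_{t=0}^{t=1}.
$$
If $a_i>0$, then $E_i$ is exceptional. So the measure
$\Theta_i\wedge\omega_t^{n-1}$ has total mass
$2\pi\int_{E_i}\omega_\e^{n-1}\to0$. Its negative part is at most
$Ce_\e\omega_Y\wedge\omega_t^{n-1}$, whose mass tends to $0$ by (B). Hence
its total variation tends to $0$, and \eqref{error} follows.

\smallskip
\noindent{\it Step 2: a truncated functional.}
Fix $A$ with $\pm\eta\leq A\omega$. Fix $B$ such that
$F_\phi+A\phi+B\geq2$ for $\phi=\phi_{i,\e}$. Let $\gamma$ be a smooth
convex function with $\gamma(x)=0$ for $x\leq-1$ and $\gamma(x)=x$ for
$x\geq1$. For $0\leq\delta<1$ and $\phi\in\cH_\e$, put
\begin{gather*}
\Gamma:=F_\phi+A\phi+\delta\ell+B,\qquad f:=\gamma(\Gamma)-A\phi-B,\\
N(\phi):=\int f\,\nu_\phi+\J_{\fa,\e}(\phi).
\end{gather*}
Along our path, $f$ is smooth and is bounded independently of $s$.

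The functions $V_a\theta_{\phi,b}$ are also bounded independently of $s$.
So \eqref{id3} gives $[\deldel g(\theta_\phi)]\,\omega_t^n=O(s)\mu_\e$ for
any smooth function $g$ on $\mathbb{R}^r$. The cross terms in
$\int[\deldel(fv(\theta_\phi))]\,\omega_t^n$ add up to
$2s\int(\partial_av)(\theta_\phi)\,V_af\,\mu_\e$, which is $O(s)$ after
integration by parts. Thus \eqref{id1} and \eqref{id4} give
$$
\frac{d^2}{dt^2}N(\phi_t)=\int[\deldel f-\eta]\,\nu_{\phi_t}+O(s).
$$
By the convexity of $\gamma$,
\begin{align*}
\deldel f-\eta\geq{}&\gamma'(\Gamma)\bigl(\deldel F_\phi-\eta+\delta\deldel\ell\bigr)\\
&+(1-\gamma'(\Gamma))(A\omega_\e-\eta-A\Omega).
\end{align*}
Here $A\omega_\e-\eta\geq0$, $\deldel\ell\geq-\omega$, and
$$
\deldel F_\phi-\eta\geq\deldel\log\omega_t^n+\deldel\lambda(\theta_\phi)-\beta_\e.
$$
Since $\Delta c\geq c\,\Delta\log c=c\,(S(\omega_t)-\tr_{\omega_t}\Ric(\mu_\e))$,
formula \eqref{id2} yields
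$[\deldel\log\omega_t^n]\geq-c\tr_{\omega_t}\Ric(\mu_\e)$. Where
$\gamma'(\Gamma)\neq0$, the function $F_\phi$ is bounded from below, and
so $c\leq Cs$. Moreover $\int\tr_{\omega_t}\omega_Y\,\omega_t^n\leq C$.
We conclude that
$$
\frac{d^2}{dt^2}N(\phi_t)\geq-C\int[\beta_\e+\delta\omega]\,\omega_t^n-O(s).
$$
Now choose $s=s(\e)$ sufficiently small. By \eqref{error},
\begin{equation}\label{almost}
\int_0^1\Bigl(\frac{d^2}{dt^2}N(\phi_t)\Bigr)_-dt\leq C\delta+o(1)
\qquad(\e\to0),
\end{equation}
where $x_-:=\max\{-x,0\}$.

\smallskip
\noindent{\it Step 3: convexity.}
Let $\Phi^0$ be the psh geodesic from $\phi_0$ to $\phi_1$. For fixed
$\kappa>0$ and small $\e$, comparison of the boundary values gives
$$
(1-\kappa)\Phi^0+\kappa\rho-C\kappa\leq\Phi^\e,\qquad
(1-\kappa)\Phi^\e+\kappa\rho-C\kappa\leq\Phi^0 .
$$
Indeed, both left sides are $\omega$-psh. So our paths converge locally
uniformly on $X^\circ$ to $\Phi^0$, provided that $s(\e)$ is small enough.

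Take $\delta=0$. Then $N\geq K_{\fa,\e}$, with equality at the endpoints,
and $K_{\fa,\e}(\phi_{i,\e})\to K_\fa(\phi_i)$. By \eqref{almost} and
Lemma~\ref{limit},
$$
K_\fa(\Phi^0_t)\leq(1-t)K_\fa(\phi_0)+tK_\fa(\phi_1).
$$
By (D) and Lemmas~\ref{limit} and \ref{dense}, this inequality extends to
all endpoints in $\cE^1$.

\smallskip
\noindent{\it Step 4: the minimizing property.}
Suppose that $\phi_0$ solves \eqref{eq}, and take $\delta>0$. Since the
first variation of $F_\phi$ is $\square\,\delta\phi$, the first variation
of $N$ is $\int\delta\phi\;\mathcal{R}\,\nu_\phi$, where
$$
\mathcal{R}:=\square\bigl(\gamma'(\Gamma)+\gamma(\Gamma)-A\phi\bigr)
-A(1-\gamma'(\Gamma))-(R_\phi-\underline R).
$$
Hence \eqref{almost} gives
\begin{equation}\label{slope}
N(\phi_{1,\e})\geq N(\phi_{0,\e})
-C\int|\mathcal{R}|\,\nu_{\phi_{0,\e}}-C\delta-o(1).
\end{equation}
On a neighborhood of $Z$ independent of $\e$, we have $\Gamma\leq-1$ at
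$\phi_{0,\e}$. There $|\mathcal{R}|\leq C(1+\tr_{\omega_\phi}\omega_Y)$.
By (B) and Lemma~\ref{approx}, the integral in \eqref{slope} therefore
converges as $\e\to0$ to the same expression at $\phi_0$.

At $\phi_0$ we use \eqref{eq}. With
$\gamma_1(x):=\gamma'(x)+\gamma(x)-x$, we find
$$
\mathcal{R}=\gamma_1'(\Gamma)\,\square\Gamma+\gamma_1''(\Gamma)|\partial\Gamma|^2
+\delta\,\square\ell-A(1-\gamma'(\Gamma)).
$$
The functions $\gamma_1'$, $\gamma_1''$ and $1-\gamma'$ are bounded and
vanish on $[1,\infty)$. So $\mathcal{R}\to0$ pointwise as $\delta\to0$.
For each of $u=F_{\phi_0},\phi_0,\ell$, both $\square u$ and
$|\partial u|^2$ are integrable, by (B) and Lemma~\ref{ibp}. Dominated
convergence gives $\int|\mathcal{R}|\,\nu_{\phi_0}\to0$.

Finally, $N(\phi_{i,\e})\to K_\fa(\phi_i)$ when $\e\to0$ and then
$\delta\to0$. Thus \eqref{slope} gives
$K_\fa(\phi_1)\geq K_\fa(\phi_0)$ for all $\phi_1\in\cH$, and
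Lemma~\ref{dense} completes the proof.
\end{proof}

\subsection{Regularity of minimizers}

\subsubsection{A priori estimates}
The following is a version of the estimates of Chen-Cheng \cite{CC1}. The
first step is modeled on Deruelle-Di Nezza \cite{DD}. The use of the
Chern-Lu formula to handle an arbitrary $v$ is due to Jubert-Pan
\cite{JP}. A barrier along $\Exc$ was used in this setting by Pan-T\^o
\cite{PT}.

\begin{proposition}\label{apriori}
Let $\phi\in\cH_\e$ solve \eqref{eq}, with $\sup\phi=0$ and
$H_\e(\phi)\leq H_0$. Put $F:=F_\phi$ and
$\tau:=\tr_{\omega_\phi}\omega_Y$. Then:
\begin{enumerate}
\item[(i)] $|\phi|+|F|\leq C$;
\item[(ii)] $\int_{Y'}\tau^p\mu_\e\leq C_{p,Y'}$ for all $p\geq1$ and all
compact $Y'\subset Y\setminus\Exc$;
\item[(iii)] all derivatives of $\phi$ are bounded on compact subsets of
$X^\circ$.
\end{enumerate}
The bounds depend on $H_0$, on $A$, and on $C^k$-bounds for
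$\lambda,w,\eta,\theta_\eta$, but not on $\e$. For fixed $\e$, the bounds
in {\rm(iii)} hold on all of $Y$.
\end{proposition}

\begin{proof}
All traces and norms refer to $\omega_\phi$. By (A), we have
$|\square F|\leq A\tr\omega_\e+C$, and
$\square\psi=\tr\omega_\psi-\tr\omega_\e+O(1)$ for all $\psi\in\cH_\e$.

\smallskip
(i) Solve $\omega_\psi^n=b^{-1}(1+F^2)^{1/2}\omega_\phi^n$ with
$\sup\psi=0$. The entropy bound gives $1\leq b\leq C$. We claim that
\begin{equation}\label{claim}
\phi\geq a\psi-C_a\qquad\text{for every }a\in(0,1).
\end{equation}
Separating large and small values of $|F|$, we obtain
$\omega_\phi^n\leq a^n\omega_\psi^n+M\mu_\e$ with $M=M(a)$. Put
$M':=2M(1-a)^{-n}$. Let $0\leq f\leq1$ be a smooth invariant function
which is $1$ on $\{\phi\leq-k\}$ and $0$ on $\{\phi\geq1-k\}$. By (C), we
can fix $k=k(a)$ so that $M'\int f\mu_\e<\int\omega^n$. Solve
$\omega_u^n=(M'f+c')\mu_\e$ with $\sup u=0$, where $c'>0$ is a constant.
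Then $|u|\leq C_a$ by (C). At a minimum of $\phi-a\psi-(1-a)u$ we have
$\omega_\phi^n\geq a^n\omega_\psi^n+2Mf\mu_\e$. So $f\leq\frac12$ and
$\phi>-k$ at that point. Hence $\phi\geq a\psi+(1-a)u-k$, which proves
\eqref{claim}.

Let $\kappa:=(A+1)a\leq1$. Then
$$
\square\bigl(F+\kappa\psi-(A+1)\phi\bigr)\geq\kappa\tr\omega_\psi-C
\geq\kappa n(|F|/b)^{1/n}-C .
$$
At a maximum of the function on the left, $F\leq C_a$. Together with
\eqref{claim} and $\phi\leq0$, this gives $F\leq C_a-\kappa\psi$ on $Y$.
By (C), $e^F$ is thus bounded in every $L^p(\mu_\e)$. By (C) again, $\phi$
and $\psi$ are bounded, and hence $F\leq C$. For the lower bound, let
$u_\e$ be as in the proof of Lemma~\ref{approx}. Apply the minimum
principle to
$$
\square\bigl(F+(A+1)\phi-u_\e\bigr)\leq C-\tr\omega_{u_\e}
\leq C-C^{-1}e^{-F/n}.
$$

\smallskip
(ii) Let $Q$ be the squared norm of the second fundamental form of the
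identity map $(Y,\omega_\phi)\to(Y,\omega_Y)$. Then
$Q\geq|\partial\tau|^2/\tau$, and the Chern-Lu formula gives
$\Delta\tau\geq Q+\langle\Ric(\omega_\phi),\omega_Y\rangle-C\tau^2$. We
have
\begin{align*}
\Ric(\omega_\phi)&=\Ric(\mu_\e)-\deldel F+\deldel\lambda(\theta_\phi),\\
\langle\deldel\lambda(\theta_\phi),\omega_Y\rangle
&=\lambda_{ab}\,\omega_Y(V_a,\overline V_b)
+\lambda_a\bigl(\tr L_{V_a}\omega_Y-V_a\tau\bigr),
\end{align*}
where we used $\deldel\theta_{\phi,a}=L_{V_a}\omega_\phi$. Therefore
\begin{equation}\label{CL}
\square\tau\geq Q+\langle\Ric(\mu_\e)-\deldel F,\omega_Y\rangle-C(1+\tau^2).
\end{equation}
Put $\psi^+:=\sum_{a_i>0}a_i\log(|s_i|^2+\e)$. Then $\psi^+\leq C$ and
$|V\psi^+|\leq C$. For large $C$, the form $C\omega_Y+\deldel\psi^+$ is
nonnegative and dominates $-\Ric(\mu_\e)$. Define the operator
$$
Pf:=\square f-\tau^{-1}\langle\deldel f,\omega_Y\rangle.
$$
Since $|\square F|\leq C(\tau+1)$, inequality \eqref{CL} gives
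$$
\square(\log\tau+\psi^+)\geq PF-C(\tau+\tau^{-1}).
$$

Fix $p\geq1$. For a large constant $m$, put
$$
q:=\psi^++m(\rho_E-\phi),\qquad B:=q-pF,\qquad u:=\log\tau+B.
$$
We have $\square(\rho_E-\phi)\geq\tau-C$. Also $Pq\geq-Cm$, because
$\deldel q\geq-m\omega_\phi$ and $|Vq|\leq Cm$. Since
$PF=(Pq-PB)/p$, we can choose $m$ so that
\begin{equation}\label{boxu}
\square u\geq-p^{-1}PB+\tau-C(1+\tau^{-1}).
\end{equation}

For large $m$ the function $e^{pu}$ vanishes to high order along $\Exc$,
so we may integrate by parts. In the rest of this step all integrals are
taken against $e^{pu}\nu_\phi$. On $(1,0)$-forms put
$$
k(\alpha,\beta):=\Re\bigl(\langle\alpha,\beta\rangle
-\tau^{-1}\langle\ii\alpha\wedge\overline\beta,\omega_Y\rangle\bigr),
$$
so that $0\leq k(\alpha,\alpha)\leq|\alpha|^2$. We use the identity
$$
(\tau\Delta B-\langle\deldel B,\omega_Y\rangle)\,\omega_\phi^n
=n(n-1)\deldel B\wedge\omega_Y\wedge\omega_\phi^{n-2}
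$$
and $\partial\log\tau=\partial u-\partial B$. Stokes' theorem gives
\begin{align*}
-\int PB&=\int\Bigl(k\bigl((p-1)\partial u+\partial B,\partial B\bigr)
-\tau^{-1}\Re\langle\ii\partial\lambda(\theta_\phi)\wedge\dbar B,\omega_Y\rangle\Bigr)\\
&\geq-\int\Bigl(\frac{p^2}4|\partial u|^2+C\tau^{-1/2}|\partial B|\Bigr).
\end{align*}
In the last term we used
$|\langle\ii\partial\theta_{\phi,a}\wedge\dbar B,\omega_Y\rangle|
\leq|V_a|_{\omega_Y}\tau^{1/2}|\partial B|$. As
$\int(\square u+p|\partial u|^2)=0$, inequality \eqref{boxu} yields
\begin{equation}\label{int}
\int\Bigl(\frac p2|\partial u|^2+\tau\Bigr)
\leq C\int\bigl(1+\tau^{-1}+\tau^{-1/2}|\partial B|\bigr).
\end{equation}

The functions $\psi^+$ and $\rho_E$ involve only exceptional divisors. So
there is $m_0$, independent of $p$ and $m$, with
$$
|\partial B|\leq C\bigl(|\partial F|+|\partial\phi|+\tau^{1/2}e^{-m_0\rho_E}\bigr).
$$
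For $f=F$ or $f=\phi$, the identity
$\int|\partial f|^2=-\int f(\square f+p\Re\langle\partial u,\partial f\rangle)$
and (i) give $\int|\partial f|^2\leq C\int(1+\tau+|\partial u|^2)$. By
Young's inequality, \eqref{int} becomes
$$
\int\tau\leq C\int\bigl(e^{-m_0\rho_E}+\tau^{-1}\bigr).
$$
For a large constant $C_1$, the contribution of
$\{\tau\geq C_1e^{-m_0\rho_E}\}$ to the right side is absorbed by the left
side. On the complement,
$$
e^{pu}(e^{-m_0\rho_E}+\tau^{-1})\leq Ce^{(pm-(p+1)m_0)\rho_E}\leq C,
$$
provided that $m\geq2m_0$. Thus $\tau^{p+1}e^{pB}$ is bounded in
$L^1(\nu_\phi)$, which proves (ii).

\smallskip
(iii) On a relatively compact open subset of $X^\circ$, the measures
$\mu_\e$ are uniformly smooth and positive. So $\tau\geq C^{-1}$ and
$\tau^{-1}\omega_Y\leq\omega_\phi\leq C\tau^{n-1}\omega_Y$ there. The
Bochner formula gives
\begin{align*}
e^{-F/2}\square\bigl(e^{F/2}|\partial F|^2\bigr)
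={}&|F_{ij}+\tfrac12F_iF_j|^2+|F_{i\bar j}|^2
+\Ric(\mu_\e)(\nabla F,\overline{\nabla F})\\
&+2\Re\langle\partial\square F,\partial F\rangle
+\tfrac12|\partial F|^2\square F-\lambda_{ab}V_aF\,V_bF .
\end{align*}
Differentiating \eqref{eq}, we get
$|\partial\square F|\leq C(\tau^{1/2}Q^{1/2}+\tau^{n+1})$. By \eqref{CL},
$\square\tau\geq Q-\tau|F_{i\bar j}|-C\tau^2$. Hence the function
$\Psi:=e^{F/2}|\partial F|^2+\tau$ satisfies
$$
\square\Psi\geq-C\tau^{n+1}\Psi .
$$
Test this with $\zeta^2\Psi^{p-1}$, where $\zeta$ is a cutoff and
$p\geq2$. Remove the powers of $\tau$ by H\"older's inequality and (ii).
For any $1<q<2<q'$, with norms now taken for $\omega_Y$, we obtain
$$
\|d(\zeta\Psi^{p/2})\|_{L^q}\leq
Cp\,\|\zeta\|_{C^1}\|\Psi^{p/2}\|_{L^{q'}(\Supp\zeta)} .
$$
Choose $q,q'$ with $q'<2nq/(2n-q)$. Moser iteration and the usual
interpolation argument then bound $\Psi$ locally by its $L^1$-norm. That
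norm is bounded, since
$\int|\partial F|^2\nu_\phi=-\int F\,\square F\,\nu_\phi\leq C$.

Thus $\omega_\phi$ is locally uniformly equivalent to $\omega_Y$, and $F$
and $\theta_\phi$ are locally uniformly Lipschitz. A solution of the
Monge-Amp\`ere equation with bounded Laplacian and positive H\"older
density has an interior $C^{2,\alpha}$-bound \cite{Wa}. Schauder
estimates, applied alternately to \eqref{eq} and to
$\nu_\phi=e^F\mu_\e$, give (iii).

For fixed $\e$, repeat the proofs of (ii) and (iii) on $Y$, with
$\rho_E=\psi^+=0$ and with $\omega_\e$ in place of $\omega_Y$.
\end{proof}

\subsubsection{A continuity path}

\begin{proposition}\label{exist}
Let $\fa=(\eta,w)$ be a datum such that $\eta\leq\eta_\mu$ and
$K_\fa\geq C^{-1}I(\cdot,0)-C$ on $\cE^1$. Then \eqref{eq} has a solution
$\phi\in\cH$. It satisfies the estimates of Proposition~\ref{apriori},
with $\mu$ in place of $\mu_\e$ and with $H_0=H(\phi)+1$.
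\end{proposition}

\begin{proof}
Choose $A_0>0$ with $-A_0\omega\leq\eta_\mu$, and consider the path
$$
(v_s,\fa_s):=\begin{cases}
(v^s,\ sA_0\fb_0)&0\leq s\leq1,\\
(v,\ (2-s)A_0\fb_0+(s-1)\fa)&1\leq s\leq2.
\end{cases}
$$
Here $\fb_0$ and the entropy are formed with the weight $v_s$.

We first show that, on $X$, all solutions $\phi\in\cH$ along this path
satisfy $H(\phi)<H_1$ for a single constant $H_1$. Let $s\leq1$ and
$\sup\phi=0$. By Lemma~\ref{ibp}, $F_\phi=sA_0\phi+c'$ for a constant
$c'$. Since $\int\phi\,\mu\geq-C$, Jensen's inequality gives $c'\leq C$,
and so $H(\phi)\leq C$. Now let $s\geq1$. Theorem~\ref{convex} applies to
$\fa_s$, so $\phi$ minimizes
$$
K_{\fa_s}=(2-s)(H+A_0\J_0)+(s-1)K_\fa .
$$
By \eqref{JI} and the hypothesis, this functional is at least
$C^{-1}I(\cdot,0)-C$, uniformly in $s$. Comparison with a fixed potential
of finite entropy bounds $I(\phi,0)$. It then bounds $\J_{\fa_s}(\phi)$
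and $H(\phi)$.

Now fix $\e$. Let $\mathcal{B}$ be the Banach space of invariant
$C^{3,\alpha}$ functions on $Y$ modulo constants. For $f\in\mathcal{B}$,
Yau's theorem gives an invariant $\omega_\e$-potential
$\phi_f\in C^{5,\alpha}$ with
$\omega_{\phi_f}^n={\rm const}\cdot e^f\mu_\e$. With the weight $v_s$ and
the datum $\fa_s$, solve the linear equation
$\square_{\phi_f}F'=R_{\phi_f}-\underline R$, and put
$$
\mathcal{T}(s,f):=F'-\log v_s(\theta_{\phi_f})\in C^{4,\alpha}/\mathbb{R}.
$$
The map $\mathcal{T}:[0,2]\times\mathcal{B}\to\mathcal{B}$ is continuous,
sends bounded sets to relatively compact sets, and vanishes at $s=0$. The
fixed points of $\mathcal{T}(s,\cdot)$ are smooth by bootstrapping. They
correspond exactly to the solutions of \eqref{eq} in $\cH_\e$ for
$(v_s,\fa_s)$.

Enlarge $H_1$ so that the fixed point $f=0$ at $s=0$ has
$H_\e<H_1$ for all $\e$. By Proposition~\ref{apriori}, the fixed points
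with $H_\e\leq H_1$ satisfy $\|f\|<C_\e$. Apply the homotopy invariance of
the Leray-Schauder degree \cite{De} to the bounded open set
$$
\{(s,f)\mid H_\e(\phi_f)<H_1,\ \|f\|<C_\e\}.
$$
The degree at $s=0$ is $1$. Hence either there is a solution for $s=2$
with $H_\e<H_1$, or there is a solution for some $s$ with $H_\e=H_1$.

Let $\e\to0$. By Proposition~\ref{apriori}, a subsequence of these
solutions converges in $C^\infty_{\rm loc}(X^\circ)$ to a solution
$\phi\in\cH$ for the limiting value of $s$. The entropies converge,
because the functions $F$ are uniformly bounded. Since $H(\phi)<H_1$, the
second alternative occurs only finitely often in this subsequence. So
$\phi$ is a solution for $s=2$. The estimates pass to the limit, by
Fatou's lemma in the case of (ii).
\end{proof}

\subsubsection{Proof of the regularity}

\begin{theorem}\label{regular}
Every minimizer $\phi_*$ of $K$ in $\cE^1$ belongs to $\cH$ and defines a
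$(v,w)$-cscK metric. When $\sup\phi_*=0$, it satisfies the estimates of
Proposition~\ref{apriori} with constants depending only on an upper bound
for $H(\phi_*)$.
\end{theorem}

\begin{proof}
We use the twisting argument of \cite{BDL20,CC2}. Take $\psi_j\in\cS$,
constant near $Z$, with $\psi_j\to\phi_*$ in $d_1$. Choose $t_j>0$ so
small that $t_j\omega_{\psi_j}\leq\omega$ and $t_j\fb_{\psi_j}\to0$
smoothly. Since $K$ is bounded from below, \eqref{JI} shows that
Proposition~\ref{exist} applies to $\fa_0+t_j\fb_{\psi_j}$. Let $\phi_j$
be the resulting solution, normalized by $E(\phi_j)=E(\phi_*)$. By
Theorem~\ref{convex},
$$
K(\phi_j)+t_j\J_{\psi_j}(\phi_j)\leq K(\phi_*)+t_j\J_{\psi_j}(\phi_*).
$$
As $K(\phi_*)\leq K(\phi_j)$, we get
$\J_{\psi_j}(\phi_j)\leq\J_{\psi_j}(\phi_*)\to0$ and
$K(\phi_j)\to K(\phi_*)$. By \eqref{JI} and (E), $\phi_j\to\phi_*$ in
$d_1$. Consequently $H(\phi_j)\to H(\phi_*)$. The estimates for $\phi_j$
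are therefore uniform. They pass to $\phi_*$, and so does the equation.
\end{proof}

\subsection{Bando-Mabuchi type uniqueness theorem}

\begin{theorem}\label{unique}
Let $\phi_0,\phi_1$ be minimizers of $K$. Then
$\omega_{\phi_1}=g^*\omega_{\phi_0}$ for some $g\in G$. If $T$ is maximal,
we can take $g\in T^{\mathbb{C}}$.
\end{theorem}

\begin{proof}
Let $\phi_t$ be the psh geodesic from $\phi_0$ to $\phi_1$. We use the
notation of \eqref{id1}--\eqref{id4} with $\e=0$. By convexity, every
$\phi_t$ is a minimizer, and $H(\phi_t)$ is bounded. So the estimates of
Theorem~\ref{regular} hold uniformly in $t$.

\smallskip
\noindent{\it Step 1: smoothness in $t$.}
Both $\phi_t$ and $\phi_{t'}$ solve the same fourth order elliptic
equation on $X^\circ$. Their difference thus solves a homogeneous linear
elliptic equation with locally uniformly smooth coefficients. It is
$O(|t-t'|)$ in $C^0$ by (D), and hence in every
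$C^k_{\rm loc}(X^\circ)$.

Mollify $\Phi$ in $t$. The mollified functions are smooth and
$\omega$-psh, and their Monge-Amp\`ere measures tend weakly to $0$. Their
fiberwise volume forms converge locally uniformly to $\omega_t^n>0$. It
follows that $\ddot\phi_t=|\partial\dot\phi_t|^2$ as distributions. By
induction on the number of $t$-derivatives, $\Phi$ is smooth on
$X^\circ\times(0,1)$, and $c=0$.

\smallskip
\noindent{\it Step 2: the vector field $U_t$ is holomorphic.}
By \eqref{id2} and \eqref{id3}, we have
$[\deldel F_{\phi_t}-\eta_\mu]=|\dbar U_t|^2$. Let $\chi\geq0$ be smooth
with compact support in $(0,1)$. Stokes' theorem and \eqref{id3} give
$$
\iint\chi\zeta_\delta\,[\deldel F_{\phi_t}]\,\nu_{\phi_t}dt
=\iint F_{\phi_t}\,[\deldel(\chi\zeta_\delta)]\,\nu_{\phi_t}dt .
$$
We have
$[\deldel(\chi\zeta_\delta)]=\chi''\zeta_\delta
+2\chi'\Re(W\zeta_\delta)+\chi[\deldel\zeta_\delta]$. By \eqref{cutoff},
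the last two terms are at most $C\delta(1+[\omega+\omega_\ell])$ in
absolute value. The function $F_{\phi_t}$ is bounded, so by (B) the right
side above tends to $\int\chi''H(\phi_t)\,dt$.

Next apply \eqref{id4} to the paths $\phi_t^{[\delta]}$, with $k$
independent of $t$. This is allowed, because \eqref{id4} is an identity
between fiber integrals of bounded multiples of $\eta\wedge\Omega^n$ and
$\Omega^{n+1}$, and so remains valid for semipositive $\Omega$. These
paths converge to $\phi_t$ smoothly on compact subsets of
$X^\circ\times(0,1)$. By (B) we obtain
$$
\int\chi''\,\J_{\fa_0}(\phi_t)\,dt=-\iint\chi\,[\eta_\mu]\,\nu_{\phi_t}dt .
$$
Adding the two identities, we find
$$
\iint\chi\,|\dbar U_t|^2\nu_{\phi_t}dt=\int\chi''K(\phi_t)\,dt=0 .
$$
So $U_t$ is holomorphic on $X^\circ$. Differentiate
$i_{U_t}\omega_t=\ii\,\dbar\dot\phi_t$ in $t$ and use
$\ddot\phi_t=U_t\dot\phi_t$. This shows that $U:=U_t$ does not depend on
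$t$. Moreover, $U$ commutes with $T$, and
\begin{equation}\label{flow}
L_{\Re U}\,\omega_t=\dot\omega_t,\qquad L_{\Im U}\,\omega_t=0 .
\end{equation}

\smallskip
\noindent{\it Step 3: extension of $U$.}
At each point of $X^\circ$ we have
$\int_0^1|U|^2_{\omega_t}dt=\int_0^1\ddot\phi_t\,dt\leq C$. So we can fix
$t$ with $|U|_{\omega_t}\in L^2(\mu)$. Since
$|U|_{\omega_Y}\leq\tau^{1/2}|U|_{\omega_t}$,
Proposition~\ref{apriori}\,(ii) gives
$|U|_{\omega_Y}\in L^q_{\rm loc}(Y\setminus\Exc,\mu)$ for every $q<2$.

Near a general point of a component $\{z_1=0\}$ of $D$ with coefficient
$d>0$, the measure $\mu$ is comparable to $|z_1|^{-2d}dV$. Choose
$q\in[1,2)$ with $q+2d\geq2$. The integrability then forces all negative
Laurent coefficients of $U$ in $z_1$ to vanish. Thus $U$ is holomorphic
outside a set of codimension two, and it extends to $X$ by normality.

The flow of $\Im U$ preserves $X_{\rm reg}$, and almost every trajectory
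stays in $X^\circ$. By \eqref{flow}, the flow preserves the measure
$\omega_t^n$. On $X_{\rm reg}$, the density of this measure is locally
unbounded exactly along $\Supp D$. Hence the flow preserves $D$, and $U$
is tangent to $D$. So $g:=\exp(\Re U)$ belongs to $G$, and \eqref{flow}
gives $\omega_{\phi_1}=g^*\omega_{\phi_0}$.

\smallskip
\noindent{\it Step 4: the case of a maximal torus.}
For a holomorphic $1$-form $\alpha$ on $Y$, the function $\alpha(U)$ is
constant, and
$\alpha(U)\,\omega_t^n=n\ii\,\alpha\wedge\dbar\dot\phi_t\wedge\omega_t^{n-1}$.
Integrate against $\zeta_\delta$, and use Stokes' theorem, the
Cauchy-Schwarz inequality and \eqref{cutoff}. This gives $\alpha(U)=0$, so
$U$ lies in the Lie algebra of the reduced automorphism group.

In a connected linear algebraic group, the centralizer of a maximal torus
is its product with a unipotent group. Thus $U=U'+U''$, where $U'$ is in
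the Lie algebra of $T^{\mathbb{C}}$ and $U''$ is nilpotent and commutes
with $T$. Suppose that $U''(y)\neq0$ at a point $y$. Then the stabilizer
of $y$ in $T^{\mathbb{C}}\times\exp(\mathbb{C}U'')$ is contained in
$T^{\mathbb{C}}$. The orbit of $y$ is locally closed, and it is the
product of a quotient of $T^{\mathbb{C}}$ with $\mathbb{C}$. The last
coordinate tends to infinity along the flow of $\Im U$, so $y$ is not
recurrent. But almost every point is recurrent, because the flow preserves
the finite measure $\omega_t^n$. Hence $U''=0$ and $g\in T^{\mathbb{C}}$.
\end{proof}

\section{Existence for a $\sigma$-soliton and a $\sigma$-extremal K\"ahler metric}
\label{sec:fano}

Let $(X,D)$ be log Fano with $\omega=\eta_\mu$, and put
$\Vol:=\int\omega^n$. In this section $\nu_\phi$, $H$, $\cH$, $\fb_\psi$
and $\J_\psi$ are formed with the weight $v=e^{-\sigma}$. The set $\cH$
does not depend on the weight.

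Let $M:=H-\J_0$ be the Mabuchi functional of the datum $-\fb_0$. Its
equation is $\square_\phi(F_\phi+\phi)=0$. By Lemma~\ref{ibp}, this is the
$\sigma$-soliton equation. Let $K^\sigma$ be the Mabuchi functional for
the weights $(1,n+1-v)$, whose equation is the $\sigma$-extremal equation.

Let $E_v$ be the functional with $\delta E_v=\int\delta\phi\,\nu_\phi$ and
$E_v(0)=0$. It is continuous on $\cE^1$ by (F). Comparing first variations
on $\cS$ and approximating, we obtain for $\chi\in\cH$
\begin{gather*}
\J_\psi(\chi)=E_v(\chi)-E_v(\psi)-\int(\chi-\psi)\,\nu_\chi,\\
M(\chi)=\int\log\frac{\nu_\chi}{e^{-\chi}\mu}\,\nu_\chi-E_v(\chi),\qquad
K^\sigma(\chi)=\int\log\frac{\omega_\chi^n}{e^{-\chi}\mu}\,\omega_\chi^n-E_v(\chi).
\end{gather*}
We use the first formula to define $\J_\psi$ also for $\psi\in\cH$. Then
\eqref{JI} still holds, by approximation.

\begin{proof}[Proof of Theorem~\ref{second}]
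By Theorem~\ref{main}, it suffices to show that $M$ is $G$-coercive if and
only if $K^\sigma$ is. Put $I_G(\phi):=\inf_{g\in G}I(g[\phi],0)$. By (E),
coercivity means a lower bound by $C^{-1}I_G-C$, and
\begin{equation}\label{IG}
I_G(\phi)\leq C\bigl(I_G(\psi)+I(\phi,\psi)\bigr).
\end{equation}

Let $\phi\in\cS$ be constant near $Z$. Fact (C) and Jensen's inequality
give $H\geq C^{-1}I(\cdot,0)-C$, and $\J_\phi-\J_0$ is bounded. So there
is $t_0\in(0,1)$, independent of $\phi$, such that Proposition~\ref{exist}
applies to $M+(1-t)\J_\phi$ for $0\leq t\leq t_0$. By Lemma~\ref{ibp} and
Theorem~\ref{convex}, we obtain a minimizer $\psi\in\cH$ of this
functional with
\begin{equation}\label{aubin}
F_\psi=-t\psi-(1-t)\phi+{\rm const}.
\end{equation}
The constants below do not depend on $\phi$.

Suppose that $M$ is coercive, and take $t=0$. By \eqref{aubin},
$$
M(\psi)+\J_\phi(\psi)=\mathcal{D}(\phi)
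:=\Vol\cdot\log\frac{\Vol}{\int e^{-\phi}\mu}-E_v(\phi).
$$
So \eqref{JI} and \eqref{IG} give
$\mathcal{D}(\phi)\geq C^{-1}I_G(\phi)-C$. The Ding functional
$\mathcal{D}$ is continuous on $\cE^1$ \cite{BBEGZ}, so this inequality
holds on $\cE^1$. As in \cite{NN}, Jensen's inequality gives
$K^\sigma\geq\mathcal{D}$ on $\cH$, and hence on $\cE^1$ by
Lemma~\ref{dense}. Thus $K^\sigma$ is coercive.

Conversely, suppose that $K^\sigma$ is coercive, and take $t=t_0$. By
\eqref{aubin}, the minimizing property of $\psi$ reads
$$
\int\log\frac{\nu_\chi}{\nu_\psi}\,\nu_\chi\geq t_0\J_\psi(\chi)
\geq C^{-1}I(\chi,\psi)\qquad(\chi\in\cH).
$$
By Lemma~\ref{dense}, the outer inequality holds for all $\chi$ of finite
entropy. Let $\chi$ be the bounded solution of $\omega_\chi^n=\nu_\psi$
\cite{EGZ09}. Then $\nu_\chi/\nu_\psi=v(\theta_\chi)$ is bounded, so
$I(\chi,\psi)\leq C$.

Put $u:=\phi-\psi$. Equation \eqref{aubin} gives
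$$
K^\sigma(\psi)-M(\psi)\leq(1-t_0)\int u\,(\omega_\chi^n-\omega_\psi^n)+C .
$$
By integration by parts and the Cauchy-Schwarz inequality,
$$
\int u\,(\omega_\chi^n-\omega_\psi^n)\leq CI(\chi,\psi)^{1/2}
\Bigl(\int\ii\partial u\wedge\dbar u\wedge\omega_{(\chi+\psi)/2}^{n-1}\Bigr)^{1/2}.
$$
By \cite[Lemma~1.9]{BBEGZ} and (E), the last integral is at most
$C(I(\phi,\psi)+I(\chi,\psi))$. Hence
$K^\sigma(\psi)-M(\psi)\leq CI(\phi,\psi)^{1/2}+C$. For every
$\phi'\in\cE^1$ we conclude that
\begin{align*}
M(\phi')+(1-t_0)\J_\phi(\phi')&\geq M(\psi)+(1-t_0)\J_\phi(\psi)\\
&\geq K^\sigma(\psi)+C^{-1}I(\phi,\psi)-C\\
&\geq C^{-1}I_G(\phi)-C .
\end{align*}
Finally let $\phi\to\phi'$ in $d_1$. Then $\J_\phi(\phi')\to0$, and
\eqref{IG} shows that $M$ is coercive.
\end{proof}

\end{document}
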